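\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\X{\mathbb{X}}
\def\v{\varepsilon}
\def\f{\frac}

\begin{document}

\title[Generic Well-posedness of the Relativistic Boltzmann Equation]{Generic Global Well-posedness of the Relativistic Boltzmann Equation with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional relativistic Boltzmann equation, in the whole space or on the torus, is globally well-posed for a dense $G_\delta$ set of nonnegative $L^1$ initial data. No smallness or symmetry is assumed. The cross section tends to a positive constant at high energy and vanishes like a power, which may be arbitrarily small, at zero relative momentum. The main step shows that any smooth compactly supported datum can be changed arbitrarily little in $L^1\cap C^k$ so that its solution stays bounded, and smooth in $(t,x)$, up to a prescribed time. The change consists of thin ultra-relativistic beams which absorb the gas where it concentrates. Their total mass is controlled by the entropy.
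\end{abstract}

\maketitle

\section{Introduction}

With the particle mass and the speed of light equal to one, the Cauchy problem for the relativistic Boltzmann equation reads
\begin{equation}\label{1.1}
\partial_tF+\hat p\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0.
\end{equation}
Here $F(t,x,p)\geq0$ is the density of particles at $x\in\Omega$ with momentum $p\in\R^3$, where $\Omega=\R^3$ or $\Omega=\T^3=\R^3/L\mathbb{Z}^3$. The energy is $p_0=\sqrt{1+|p|^2}$ and the velocity is $\hat p=p/p_0$. We write $\langle p,q\rangle=p_0q_0-p\cdot q$ and
\begin{equation}\label{1.2}
g^2=2(\langle p,q\rangle-1),\qquad s=g^2+4,\qquad v_\phi=\f{g\sqrt s}{2p_0q_0}\leq|\hat p-\hat q|.
\end{equation}
The collision operator is
\begin{align}\label{1.3}
Q(F_1,F_2)&=\int_{\R^3}\int_{\mathbb{S}^2}v_\phi\,\sigma(g,\theta)\,[F_1(p')F_2(q')-F_1(p)F_2(q)]\,d\omega dq\nonumber\\
&=:Q_+(F_1,F_2)-F_1\,\nu[F_2],
\end{align}
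where $d\omega$ is the uniform probability measure. In the center-of-momentum frame the outgoing momenta $p',q'$ are $\pm\f g2\omega$, and $\theta$ is the angle between $p$ and $p'$. Symmetrizing $\sigma$ does not change $Q(F,F)$, so we assume $\sigma(g,\theta)=\sigma(g,\pi-\theta)$. Then $Q_+$ is symmetric. The measure $v_\phi\sigma\,d\omega dpdq$ is invariant under the exchange of incoming and outgoing momenta \cite{Glassey}. Hence
\begin{equation}\label{1.4}
\int Q_+(F_1,F_2)\psi\,dp=\iiint v_\phi\,\sigma\,F_1(p)F_2(q)\psi(p')\,d\omega dpdq,
\end{equation}
and
\begin{equation}\label{1.5}
\int Q(F,F)\,(1,p,p_0)\,dp=0,\qquad \int Q(F,F)\ln F\,dp\leq0.
\end{equation}
We denote by $J(p)=e^{-p_0}$ the J\"uttner equilibrium.

Local solutions of \eqref{1.1} go back to Bichteler \cite{Bichteler}. Unique global solutions near equilibrium were obtained by Glassey and Strauss \cite{GS} for hard potentials and by Strain \cite{Strain} for soft potentials. For data near vacuum see \cite{Glassey2,HLPZ}. Extending the method of Duan, Huang, Wang and Yang \cite{DHWY}, Wang \cite{Wang} allowed perturbations of equilibrium of large amplitude, provided that their relative entropy and their $L^1_xL^\infty_p$ norm are small. For general large data, Dudy\'nski and Ekiel-Je\.zewska \cite{DE} constructed renormalized solutions in the sense of DiPerna and Lions \cite{DL}. As stressed in \cite{Wang}, this theory gives neither $L^\infty$ bounds nor uniqueness.

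Recent work on the Newtonian equation indicates what can be expected for large data. In one space dimension, Zhu \cite{Zhu} proved global well-posedness for hard spheres, after results of Biryuk, Craig and Panferov \cite{BCP} and Wynter \cite{Wynter} for modified kernels. In three dimensions, Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} obtained blow-up from smooth data for very hard potentials by lifting an implosion of the Euler equations. Smooth implosions also exist for the relativistic Euler equations \cite{SWZ}. Moreover, nonunique renormalized solutions for hard spheres are constructed in \cite{OAI}. So well-posedness for all large data is doubtful, and the natural question is whether it holds for typical large data. In this paper we show that it does, in the sense of Baire category in $L^1$.

Put $\bar\sigma(g)=\int_{\mathbb{S}^2}\sigma(g,\theta)d\omega$. We work under the following hypothesis.\\[1mm]
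{\it
\noindent{\bf H).} For some $\kappa\in(0,2]$,
\begin{equation}\label{1.6}
0\leq\sigma(g,\theta)\lesssim\Big(\f g{\sqrt s}\Big)^\kappa\lesssim\bar\sigma(g),\qquad\lim_{g\to\infty}\bar\sigma(g)=1.
\end{equation}}
The value $1$ is only a normalization. Examples are $\sigma=(g/\sqrt s)^\kappa$ and $\sigma=\min\{1,g/g_0\}$. The second is the hard ball cross section modified below an arbitrarily small threshold $g_0>0$. It belongs to the class of hard potentials in \cite{Wang}, and so does the first when $\kappa\leq1$.

We use two notions of solution. Let
\begin{equation*}
\X^k=L^1(\R^3_p;C^k(\Omega)),\qquad \X=\X^0,\qquad\|F\|_\X=\int\sup_x|F(x,p)|\,dp.
\end{equation*}
When $\Omega=\R^3$, elements of $C^k(\Omega)$ and their derivatives are required to vanish at infinity. A \emph{regular solution} on $[0,T]$ is a nonnegative solution such that $F\in C^\infty([0,T];\X^k)$ and $p_0^kF\in L^\infty$ for every $k$. It conserves mass, momentum and energy.

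Write $F^\#(t,x,p)=F(t,x+t\hat p,p)$. A \emph{weak solution} is a measurable $F\geq0$ with $F(0)=F_0\in L^1$ such that, for every $t$, we have $\|F(t)\|_{L^1}\leq\|F_0\|_{L^1}$ and, almost everywhere,
\begin{equation}\label{1.7}
F^\#(t)=\Phi[F](t):=F(0)e^{-\int_0^t\nu[F]^\#}+\int_0^tQ_+(F,F)^\#(t')\,e^{-\int_{t'}^t\nu[F]^\#}dt'.
\end{equation}
This is the exponential form of the equation used in \cite{DL}. Regular solutions, and the renormalized solutions given by the DiPerna--Lions construction, are weak solutions.

Let $L^1_+$ be the cone of nonnegative functions in $L^1(\Omega\times\R^3)$. Our first result is the following.

\begin{theorem}[Generic Global Well-posedness]\label{thm1.1}
Let $\Omega=\T^3$ or $\R^3$ and assume {\bf H)}. There is a dense $G_\delta$ subset $\mathcal{G}$ of $L^1_+$ such that the following holds for each $F_0\in\mathcal{G}$.
\begin{enumerate}
\item Problem \eqref{1.1} has exactly one weak solution $F$ on $[0,\infty)$. It belongs to $C([0,\infty);L^1)$ and conserves mass.
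\item If $F^m$ are any weak solutions with $F^m(0)\to F_0$ in $L^1$, then
$$\sup_{0\leq t\leq T}\|F^m(t)-F(t)\|_{L^1}\to0\quad\mbox{for every }T>0.$$
\item For every $T$, $F$ is a limit of regular solutions in $C([0,T];L^1)$.
\end{enumerate}
\end{theorem}

It is deduced from the next theorem, which contains the main work.

\begin{theorem}[Regular Solutions for Dense Data]\label{thm1.2}
Let $\Omega=\T^3$ or $\R^3$ and assume {\bf H)}. Let $0\leq F_0\in C_c^\infty(\Omega\times\R^3)$, $T>0$, $\v>0$ and $k\in\mathbb{N}$ be arbitrary. There exists $0\leq G_0\in C^\infty_c(\Omega\times\R^3)$ with
\begin{equation}\label{1.8}
\|G_0\|_{L^1}+\|G_0\|_{C^k_{x,p}}\leq\v
\end{equation}
such that the equation has a regular solution on $[0,T]$ with initial datum $F_0+G_0$.
\end{theorem}

\begin{remark}
Theorem \ref{thm1.1} also holds for generic smooth data. Let $\mathcal{Z}$ be the closure of the nonnegative $C_c^\infty$ functions for the family of norms $L^1$, $C^k$, $k\geq0$. Then $\mathcal{G}\cap\mathcal{Z}$ is a dense $G_\delta$ subset of $\mathcal{Z}$.
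\end{remark}

\begin{remark}
By Lemma \ref{lem3.3}, adding $G_0$ changes the solution only by $O(\v)$ in $L^1$ on any compact time interval where the solution with datum $F_0$ is regular. However, the energy of $G_0$ is not controlled, and $G_0$ depends on $T$. We do not obtain density in the energy norm, and a generic element of $L^1_+$ has infinite energy. The exactly constant cross section, $\kappa=0$, is also left open; we use $\kappa>0$ only in \eqref{4.8}.
\end{remark}

The quantity behind these results is the entropy met by a light ray,
\begin{equation}\label{1.9}
\mathcal{S}_T[F](x,e)=\int_0^T\int_{\R^3}(1-e\cdot\hat p)\,\Big\{F\ln\Big(1+\f FJ\Big)\Big\}(t,x+te,p)\,dpdt,\qquad e\in\mathbb{S}^2.
\end{equation}

\begin{theorem}[Continuation Criterion]\label{thm1.3}
Assume {\bf H)}. Let $0\leq F_0\in C_c^\infty(\Omega\times\R^3)$, and let $F$ be a regular solution of \eqref{1.1} on $[0,T]$ for all $T<T_*<\infty$. If $\sup_{x,e}\mathcal{S}_{T_*}[F](x,e)<\infty$, then $F$ extends as a regular solution beyond $T_*$.
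\end{theorem}

Let us describe the proof of Theorem \ref{thm1.2}. When a particle of very large energy hits an ordinary one, both typically leave with very large energy and almost in the direction of the first. Such nearly parallel particles hardly collide with each other. So a beam with direction $e_i$ and density $b_i(t,x)$ acts on the rest of the gas as an absorber. This leads to the system
\begin{equation}\label{1.10}
\begin{cases}
\partial_tf+\hat p\cdot\nabla_xf=Q(f,f)-af,\qquad a=\sum_i(1-e_i\cdot\hat p)\,b_i,\\[1mm]
\partial_tb_i+e_i\cdot\nabla_xb_i=b_i\int(1-e_i\cdot\hat p)f\,dp.
\end{cases}
\end{equation}
The absorbed entropy is bounded by a constant $H$ which does not depend on the beams:
\begin{equation}\label{1.11}
\sum_i\int_\Omega b_i(0,x)\,\mathcal{S}_T[f](x,e_i)\,dx\leq H.
\end{equation}
By a fixed point argument we place beams only on rays where $\mathcal{S}_T$ exceeds a large number $\Lambda$, and make them strong enough to keep it below $\Lambda+1$, in an averaged sense. By \eqref{1.11} their total mass is at most $H/\Lambda$. The bookkeeping recalls geometric flows with surgery, where each operation uses up a definite amount of a finite resource.

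Next we show that a bound on $\mathcal{S}_T$, however large, implies boundedness. Short light rays meet few particles. By the continuity equation inside light cones, few particles collide again soon after a collision, and this holds in every Lorentz frame. We turn this fact into a weighted $L^8$ estimate, which implies an $L^\infty$ estimate.

Finally we realize \eqref{1.10} within \eqref{1.1}. Beams with different directions would collide with each other. We prevent this by confining them to disjoint periodic families of thin tubes, the geometry of the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. Theorem \ref{thm1.1} then follows from weak-strong stability and the Baire theorem, as in the work of Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} and of Galeati \cite{Galeati} on the Euler equations.

\medskip

\noindent{\bf Organization of the paper.} Section 2 contains estimates on the gain term, and Section 3 treats local existence and stability. In Section 4 we prove the a priori bound and Theorem \ref{thm1.3}. The beams are constructed in Section 5, which proves Theorem \ref{thm1.2}. Theorem \ref{thm1.1} is proved in Section 6. One geometric lemma is proved in the appendix.

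\medskip

\noindent{\bf Notations.} We write $A\lesssim B$ for $A\leq CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants may always depend on $\sigma$ and $\Omega$. Free transport is $S(t)F=F(x-t\hat p,p)$. The particle current of $f$ is $(n,\mathbf{j})=\int(1,\hat p)f\,dp$. We fix
$$w(p)=p_0^{24},\qquad\alpha=\f1{56},\qquad\rho_j=2^{-j-1}\quad(j\geq0).$$

\section{Preliminaries}

Set $B(p,q)=v_\phi\bar\sigma(g)$ and $B_*(p,q)=v_\phi(g/\sqrt s)^\kappa$. Then $\nu[f](p)=\int B(p,q)f(q)dq$ and
\begin{equation}\label{2.1}
B\approx B_*\lesssim|\hat p-\hat q|\leq 2.
\end{equation}
We sort collisions by their relative momentum. Put $\iota(p,q)=0$ if $g>\f12$, and $\iota(p,q)=j\geq1$ if $2^{-j-1}<g\leq2^{-j}$.

The mass shell is a hyperbolic space with the Lorentz invariant measure $dp/p_0$. For a momentum $u$ and $0<\rho\leq\f12$, let $\mathbb{B}(u,\rho)$ be the set of momenta whose speed in the rest frame of $u$ is less than $\rho$. It is a geodesic ball of radius comparable to $\rho$. For $\Theta(p)\geq0$, let $[\Theta]_\rho$ be the supremum over $u$ of the mean of $\Theta$ on $\mathbb{B}(u,\rho)$ with respect to $dp/p_0$. By the Fubini theorem,
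\begin{equation}\label{2.2}
\int_U\Theta\,\f{dp}{p_0}\leq[\Theta]_\rho\int_{U^\rho}\f{dp}{p_0},\qquad U^\rho:=\bigcup_{u\in U}\mathbb{B}(u,\rho).
\end{equation}

Fix $q$, and regard $d\pi_q=B_*(p,q)\,dp\,d\omega$ as a measure on the pairs $(p,p')$. In the rest frame of $q$, describe $p$ by its kinetic energy $E=g^2/2$ and its direction $\xi\in\mathbb{S}^2$, and likewise $p'$ by $(E',\xi')$. With $d\xi$ the area measure,
\begin{equation*}
\f{dp}{p_0}=\sqrt{E(E+2)}\,dEd\xi,\qquad B_*\,dp=\f{\beta(E)}{q_0}\,dEd\xi,\qquad\beta(E)=E^{1+\f\kappa2}(E+2)^{1-\f\kappa2}.
\end{equation*}
Computing $\langle p',q\rangle$ in the center-of-momentum frame gives $z:=E'/E=\cos^2(\theta/2)$. Thus $z$ is uniformly distributed on $[0,1]$ under $d\omega$. The mass shell condition for $q'$ reads $\langle p,p'\rangle=1+E-E'$. It follows that, given $z$, the vector $\xi'$ is uniformly distributed on the circle around $\xi$ whose angular radius $\vartheta\leq\f\pi2$ satisfies
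\begin{equation}\label{2.3}
\sin^2\vartheta=\f{2(1-z)}{zE+2}.
\end{equation}
Call this probability measure $c(\xi,d\xi')$. Since $d\xi\,c(\xi,d\xi')=d\xi'\,c(\xi',d\xi)$, we have
\begin{equation}\label{2.4}
d\pi_q=B_*(p,q)\,dp\,dz\,c(\xi,d\xi')=\f{\beta(E)}{q_0E}\,1_{E'<E}\,dE\,c(\xi',d\xi)\,dE'd\xi'.
\end{equation}
Writing $E=E'/z$ and using $\beta(E'/z)\leq z^{-2}\beta(E')$, we obtain
\begin{equation}\label{2.5}
z^3d\pi_q\leq B_*(p',q)\,dp'\,dz\,c(\xi',d\xi).
\end{equation}

For $f(p)\geq0$ and a large constant $C_0$, define the positive linear operator $K_f$ by
\begin{equation}\label{2.6}
\int(K_fG)\,\psi\,dp=C_0\int f(q)\int_{\{p_0'\leq4zp_0\}}G(p)\psi(p')\,d\pi_q\,dq.
\end{equation}

\begin{lemma}\label{lem2.1}
For $f,G\geq0$ and $k\geq3$,
\begin{equation*}
Q_+(f,f)\leq K_ff,\qquad\|K_fG\|_{L^1_p}\lesssim\|f\|_{L^1_p}\|G\|_{L^1_p},\qquad K_f(p_0^{-k})\leq C_k\|f\|_{L^1_p}\,p_0^{-k}.
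\end{equation*}
\end{lemma}
\noindent{\bf Proof.} In the center-of-momentum frame, the four-vector $2zp+2(1-z)q-p'$ is the image of $p'$ under the half turn about the collision axis. So it lies on the mass shell, and
$$p_0'\leq2zp_0+2(1-z)q_0.$$
Hence $p_0'\leq4zp_0$ or $p_0'\leq4(1-z)q_0$. Exchanging $p$ and $q$ exchanges these two cases, so the first claim follows from \eqref{1.4} and \eqref{1.6}. The second follows from \eqref{2.1}. For the third, use $p_0^{-k}\leq4^kz^3(p_0')^{-k}$ in \eqref{2.6}, and then \eqref{2.5}. $\hfill\Box$

\begin{lemma}\label{lem2.2}
For $f\geq0$ and $\phi=w^7f^8$,
\begin{equation*}
Q_+(f,f)(p)\lesssim p_0^{-12}\Big(\int\phi\,dq\Big)^{\f14}.
\end{equation*}
\end{lemma}
\noindent{\bf Proof.} Let $h=wf$. By \eqref{1.4}, the inequality $2h(p)h(q)\leq h(p)^2+h(q)^2$ and symmetry,
$$\int Q_+(f,f)\psi\,dp\lesssim\int h(q)^2\int\f{\psi(p')}{w(p)w(q)}\,d\pi_q\,dq\qquad(\psi\geq0).$$
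Since $p_0'\leq2p_0q_0$ and $1+E\leq2p_0q_0$,
$$\f1{w(p)w(q)}\lesssim(p_0')^{-12}q_0^{-9}(1+E)^{-3}.$$
In the last expression of \eqref{2.4} we have $\beta(E)/E\leq E+2$, so the integral over $E$ is bounded. Moreover, the inequality $g(p',q)\geq|p'-q|/\sqrt{p_0'q_0}$ of \cite{GS} gives
$$\f{dE'd\xi'}{q_0}\leq\f{dp'}{p_0'q_0\,g(p',q)}\leq\f{dp'}{|p'-q|}.$$
As $h(q)^2=q_0^6\phi(q)^{1/4}$, we find
$$Q_+(f,f)(p')\lesssim(p_0')^{-12}\int\f{\phi(q)^{1/4}}{q_0^3\,|p'-q|}\,dq.$$
The H\"older inequality completes the proof. $\hfill\Box$

\medskip

For given $p$ and $q$ the outgoing momentum lies on a surface, and a function with small means on balls can be large on that surface. The next lemma shows that small means are nevertheless enough in $L^8$. It is a form of the smoothing of the gain term discovered by Lions \cite{Lions}; see \cite{Andreasson} for the relativistic case. We need it uniformly in the frame and in the relative momentum. The proof is in the appendix.

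\begin{lemma}\label{lem2.3}
Let $0\leq\Theta(p)\leq1$ and $\phi(p)\geq0$. For all $q$ and all $j\geq0$,
\begin{equation*}
\int_{\{\iota(p,q)=j\}}z^3\,\Theta(p')\,\phi(p)^{\f18}\phi(p')^{\f78}\,d\pi_q\lesssim[\Theta]_{\rho_j}^\alpha\int_{\{\iota(p,q)\geq j\}}B(p,q)\phi(p)\,dp.
\end{equation*}
\end{lemma}

\section{Local Existence and Stability}

We consider \eqref{1.10} with finitely many beams and with a factor in front of the collision operator:
\begin{equation}\label{3.1}
\begin{cases}
\partial_tf+\hat p\cdot\nabla_xf=\chi Q(f,f)-af,\qquad a=\sum_i(1-e_i\cdot\hat p)\,b_i,\\[1mm]
\partial_tb_i+e_i\cdot\nabla_xb_i=b_i\,(n-e_i\cdot\mathbf{j}).
\end{cases}
\end{equation}
Either $\chi\equiv1$, or $\chi(t)=\min\{1,M/\|f(t)\|_\X\}$, in which case we say that the system is truncated at level $M$. Equation \eqref{1.1} is the case with $\chi\equiv1$ and no beams.

\begin{lemma}\label{lem3.1}
Let $f(0)=F_0$ and $b_i(0)$ be nonnegative, smooth and compactly supported. Then \eqref{3.1} has a unique maximal mild solution, with $f$ continuous in $\X$ and $b_i$ continuous in $C(\Omega)$. It is nonnegative, depends continuously on the data, and can be continued as long as $\|f\|_\X$ is bounded. Spatial supports grow with speed at most one. For $k\geq3$,
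\begin{equation}\label{3.2}
\|p_0^kf(t)\|_{L^\infty}\leq\|p_0^kF_0\|_{L^\infty}\exp\Big(C_k\,t\sup_{[0,t]\times\Omega}\chi n\Big).
\end{equation}
In particular, the truncated system is globally solvable, with bounds on $f$ independent of the beams. If $\chi\equiv1$, then $f$ is $C^\infty$ in time with values in every $\X^k$.
\end{lemma}
\noindent{\bf Proof.} The transport operators generate strongly continuous groups of isometries on $\X^k$ and $C^k(\Omega)$. We have
$$\sup_x|Q_+(F_1,F_2)|\leq Q_+(\sup_x|F_1|,\sup_x|F_2|).$$
By \eqref{1.4} and \eqref{2.1}, the quadratic terms in \eqref{3.1} are therefore bounded bilinear maps on these spaces. The Picard iteration gives existence, uniqueness, continuous dependence and the statement on supports. It gives nonnegativity after a large multiple of $f$ is added to both sides of the first equation. The $b_i$ stay bounded as long as $\|f\|_\X$ does. After $k$ differentiations in $x$ the system is linear in the derivatives of order $k$, so smoothness persists by induction on $k$.

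By Lemma \ref{lem2.1},
$$f(t)\leq S(t)F_0+\int_0^tS(t-t')K_{\chi f}f(t')\,dt'.$$
Iterate this inequality, keeping the operator $K_{\chi f}$ fixed. The remainder tends to zero in $L^1_pL^\infty_x$ by the second bound of Lemma \ref{lem2.1}. The third bound, applied to each term of the resulting series, gives \eqref{3.2}. $\hfill\Box$

\begin{lemma}\label{lem3.2}
Let $\mathsf{S}(t)$ be a strongly continuous group of isometries of a Banach space $\mathbb{E}$, and let $\mathsf{Q}$ be a bounded bilinear map on $\mathbb{E}$. Let $U_m$ be a bounded sequence in $C([0,T];\mathbb{E})$ such that
\begin{equation*}
U_m(t)=\mathsf{S}(t)U_m(0)+\int_0^t\mathsf{S}(t-t')\mathsf{Q}(U_m,U_m)(t')\,dt'+o(1)
\end{equation*}
uniformly on $[0,T]$. Then, for large $m$, the exact mild solution with datum $U_m(0)$ exists on $[0,T]$.
\end{lemma}
\noindent{\bf Proof.} As long as the distance $d(t)$ between the exact solution and $U_m$ is at most $1$, we have $d(t)\leq o(1)+C\int_0^td(t')dt'$. The Gronwall inequality gives $d\leq o(1)e^{CT}$. $\hfill\Box$

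\medskip

The last lemma is a weak-strong estimate of the type introduced by Lions \cite{Lions}. Since $B$ is bounded, no moments are needed.

\begin{lemma}\label{lem3.3}
Let $\bar F$ be a regular solution on $[0,T]$. There is a constant $C$, depending on $\bar F$, such that every weak solution $F$ on $[0,T]$ satisfies
\begin{equation*}
\|F(t)-\bar F(t)\|_{L^1}\leq e^{Ct}\|F(0)-\bar F(0)\|_{L^1},\qquad0\leq t\leq T.
\end{equation*}
\end{lemma}
\noindent{\bf Proof.} Since $\nu[F]\lesssim\int Fdp$, the function $\nu[F]^\#$ is integrable in time for almost every $(x,p)$. By \eqref{1.7}, so is $Q_+(F,F)^\#$, and the equation holds along almost every characteristic. Let $D=(\bar F-F)_+$. Everywhere we have
$$\bar F(p')\bar F(q')-F(p')F(q')\leq D(p')\bar F(q')+\bar F(p')D(q').$$
On $\{\bar F>F\}$ we also have $F\nu[F]-\bar F\nu[\bar F]\leq\bar F\,\nu[|F-\bar F|]$. Thus
$$\partial_tD^\#\leq\big\{2Q_+(D,\bar F)+\bar F\,\nu[|F-\bar F|]\big\}^\#.$$
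The integral of the right side is at most $C\|\bar F\|_\X\|F-\bar F\|_{L^1}$. Now use
$$\|F-\bar F\|_{L^1}=2\|D\|_{L^1}+\iint(F-\bar F)\,dpdx.$$
The last term does not exceed its initial value, so the Gronwall inequality applies. $\hfill\Box$

\section{Global Estimates}

In this section $\Omega=\T^3$, and functions on $\Omega$ are viewed as periodic functions on $\R^3$. Constants may depend on an upper bound for $T$.

\subsection{Estimates of the Optical Depth}

Put $\varpi(r)=1/\ln(2+r^{-1})$, which is bounded and increasing on $(0,\infty)$. Consider a bounded current $(n,\mathbf{j})$ on $\{t>0\}$ with
\begin{equation}\label{4.1}
|\mathbf{j}|\leq n,\qquad\partial_tn+\nabla_x\cdot\mathbf{j}\leq0\ \mbox{ in distributions},\qquad n=0\ \mbox{ for }t>T.
\end{equation}
We call it \emph{$A$-transparent} if, for each $e$ in a dense subset of $\mathbb{S}^2$ and each bounded interval $I\subset(0,\infty)$,
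\begin{equation}\label{4.2}
\int_I(n-e\cdot\mathbf{j})(t,x+te)\,dt\leq A\,\varpi(|I|)\quad\mbox{for almost every }x.
\end{equation}
The left side is the Minkowski line integral of the current along a null segment, so it has the same value in all frames.

The current of a solution of \eqref{3.1} on $[0,T]$, extended by zero, satisfies \eqref{4.1}. For every $r>0$,
$$f\leq r^{-\f12}J+\f{f\ln(1+f/J)}{\ln(1+r^{-1/2})}.$$
Taking $r=|I\cap[0,T]|$, we obtain
\begin{equation}\label{4.3}
\int_I(n-e\cdot\mathbf{j})(t,x+te)\,dt\leq C_T\big(1+\mathcal{S}_T[f](x,e)\big)\,\varpi(|I|).
\end{equation}

Given an event $X\in[0,T]\times\R^3$ and a momentum $u$, let $(\tau,y)$ be coordinates in the rest frame of $u$ with origin at $X$. Let $(n_u,\mathbf{j}_u)$ be the components of the current in that frame. For $\lambda\geq1$ and $0<\rho\leq\f12$ define
\begin{equation}\label{4.4}
\mathcal{D}_\lambda(X,u,\rho)=\rho^{-3}\int_0^\infty\tau^{-3}e^{-\f12\lambda u_0\tau}\int_{|y|<\rho\tau}n_u(\tau,y)\,dy\,d\tau.
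\end{equation}

\begin{lemma}\label{lem4.1}
For an $A$-transparent current,
\begin{equation*}
\mathcal{D}_\lambda(X,u,\rho)\leq CA\min\big\{\rho^{-1}\ln\rho^{-1},\ \rho^{-3}\delta(\lambda)\big\},
\end{equation*}
where $\delta(\lambda)=\varpi(2\lambda^{-1/2})+e^{-\sqrt\lambda/2}$ and $C$ is independent of $X,u,\rho,\lambda$.
\end{lemma}
\noindent{\bf Proof.} Mollify in $x$ and forward in $t$. This preserves \eqref{4.1} and \eqref{4.2}, and the kernel in \eqref{4.4} is integrable. So we may assume that the current is smooth and that \eqref{4.2} holds for all $x$ and $e$. A null segment of duration $\tau$ in the frame of $u$ has duration at most $2u_0\tau$ in the original frame.

We first use the light cone. By \eqref{4.1},
$$\int_{|y|<\tau}n_u(\tau,y)\,dy\leq\int_0^\tau r^2\int_{\mathbb{S}^2}(n_u-\xi\cdot\mathbf{j}_u)(r,r\xi)\,d\xi dr.$$
Multiply by $\tau^{-3}$, integrate, and apply \eqref{4.2} on each generator of the cone. This gives
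\begin{equation}\label{4.5}
\int_0^{\tau_0}\tau^{-3}\int_{|y|<\tau}n_u\,dy\,d\tau\leq2\pi A\,\varpi(2u_0\tau_0)\qquad\mbox{for all }\tau_0>0.
\end{equation}
Splitting \eqref{4.4} at $u_0\tau=\lambda^{-1/2}$ proves the second bound.

For the first bound, consider the tube $\{\tau_1<\tau<2\tau_1,\ |y|<2\rho\tau_1\}$, which lies in the future of $X$. Fix a unit vector $\xi$ and write $2n_u=(n_u-\xi\cdot\mathbf{j}_u)+(n_u+\xi\cdot\mathbf{j}_u)$. The null lines of direction $\pm\xi$ which meet the tube are parametrized by a set of values of $y\mp\tau\xi$ of measure at most $C\rho^2\tau_1^3$. By \eqref{4.2}, the range $\tau_1<\tau<2\tau_1$ therefore contributes at most $CA\rho^{-1}\varpi(2u_0\tau_1)$ to \eqref{4.4}.

On $\{|y|<\tau/2\}$ the original time is at least $u_0\tau/2$, so only $u_0\tau\leq2T$ matters. The sum of $\varpi(2r)$ over dyadic $r\in[\exp(-\rho^{-2}),2T]$ is at most $C\ln\rho^{-1}$. Finally, by \eqref{4.5}, the range $u_0\tau\leq2\exp(-\rho^{-2})$ contributes at most $CA\rho^{-3}\rho^2$. $\hfill\Box$

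\subsection{Weighted $L^\infty$-Estimates}

With finitely many beams we can impose \eqref{4.2} only approximately. We therefore state the a priori bound for sequences.

\begin{lemma}\label{lem4.2}
Let $f^m$ be solutions on $[0,T]$ of systems of the form \eqref{3.1}, all with the same datum $0\leq F_0\in C_c^\infty$. The beams may depend on $m$. Suppose that the currents of $f^m$ are bounded in $L^\infty$ and converge weakly-$*$ to an $A$-transparent current. Then
\begin{equation*}
\limsup_{m\to\infty}\ \sup_{0\leq t\leq T}\|wf^m(t)\|_{L^\infty}\leq C_1(F_0,T,A).
\end{equation*}
The constant $C_1$ does not depend on the $L^\infty$ bound of the currents or on the truncation.
\end{lemma}
\noindent{\bf Proof.} We omit the index $m$. Constants $C$ depend only on $F_0,T,A$. Constants $C_*$ may also depend on the uniform bound of the currents. Put
$$h=wf,\qquad\phi=w^{-1}h^8,\qquad\nu_i=\chi\int_{\{\iota(p,q)=i\}}B(p,q)f(q)\,dq,\qquad\nu=\sum_{i\geq0}\nu_i.$$
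Then $\nu_i\leq C_*2^{-i}$, and $h\leq C_*$ by \eqref{3.2}.

\medskip

\noindent{\it Step 1. The next collision.} For $\lambda\geq1$ define $\Theta_i(t,x,p)$ by
$$\Theta_i^\#(t)=\int_t^Te^{-\lambda(t'-t)}\,\nu_i^\#(t')\,e^{-\int_t^{t'}\nu^\#}\,dt'.$$
This is the discounted probability that the next collision is of class $i$. Clearly $\Theta_i\leq\min\{1,C_*2^{-i}\}$.

Along the world line of a particle with momentum $p$, the time $\tau$ of the frame of $u$ satisfies $dt/p_0=d\tau/\langle u,p\rangle$. Also $n_u=\int\langle u,q\rangle f\,dq/q_0$. Hence
$$\nu_i\,dt\leq\f{d\tau}{\langle u,p\rangle}\int_{\{\iota(p,q)=i\}}\f{g\sqrt s}2\,\bar\sigma(g)f(q)\,\f{dq}{q_0}\leq C2^{-(1+\kappa)i}\,n_u\,d\tau.$$
For $i\geq1$ we used \eqref{1.6} and $\langle u,p\rangle,\langle u,q\rangle\geq1$. For $i=0$ we used $\f12g\sqrt s\leq\langle p,q\rangle\leq2\langle u,p\rangle\langle u,q\rangle$.

If $p\in\mathbb{B}(u,\rho)$, its world line through $X$ is $y=\tau v$ with $|v|<\rho$, and $t'-t\geq u_0\tau/2$ on it. Moreover $dp/p_0\approx dv$ on this ball. Thus
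\begin{equation}\label{4.6}
\mbox{the mean of }\Theta_i(X,\cdot)\mbox{ on }\mathbb{B}(u,\rho)\mbox{ is at most }C2^{-(1+\kappa)i}\,\mathcal{D}_\lambda(X,u,\rho),
\end{equation}
where $\mathcal{D}_\lambda$ is computed for the current of $f^m$.

For fixed $\lambda$ and $\rho$, the kernel of the linear functional \eqref{4.4} depends continuously on $(X,u)$ in $L^1(\R^{1+3})$. So $\mathcal{D}_\lambda$ converges to its value for the limit current, uniformly for $X\in[0,T]\times\T^3$ and bounded $u$. We now apply Lemma \ref{lem4.1} to the limit current. Given $\lambda$ and $R\geq1$, for all large $m$, all $X$, all $i$ and all $j\leq R$, we obtain
\begin{equation}\label{4.7}
[\Theta_i(X,\cdot)1_{p_0\leq R}]_{\rho_j}\leq\v_{ij}:=\min\Big\{1,\ C2^{-(1+\kappa)i}\min\{(j+1)2^j,\,8^j\delta(\lambda)\}\Big\}.
\end{equation}

Summing two geometric series gives
$$\sum_{i\geq0}2^{\alpha i}\min\big\{1,\,C2^{-(1+\kappa)i}(j+1)2^j\big\}^\alpha\leq C\big((j+1)2^j\big)^{\f\alpha{1+\kappa}}.$$
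Since $\kappa>0$, the right side multiplied by $2^{-\alpha j}$ is summable in $j$. Each $\v_{ij}$ tends to zero as $\lambda\to\infty$. By dominated convergence,
\begin{equation}\label{4.8}
\gamma(\lambda):=\sum_{i,j\geq0}2^{\alpha(i-j)}\,\v_{ij}^\alpha\longrightarrow0\qquad\mbox{as }\lambda\to\infty.
\end{equation}

\medskip

\noindent{\it Step 2. The $L^8$ estimate.} Consider the finite quantity
$$Y=\sum_{i\geq0}2^{\alpha i}\int_0^T\iint e^{-\lambda t}\,\nu_i\,\phi\,dpdxdt.$$
Since $a\geq0$, Lemma \ref{lem2.1} yields
\begin{equation}\label{4.9}
\partial_t\phi+\hat p\cdot\nabla_x\phi+\nu\phi\leq8h^7K_{\chi f}f.
\end{equation}
Integrate along characteristics and insert the result into $Y$. By the Fubini theorem,
\begin{equation}\label{4.10}
Y\leq\sum_{i\geq0}2^{\alpha i}\Big\{\iint(\Theta_i\phi)(0)\,dpdx+8\int_0^T\iint e^{-\lambda t}\,\Theta_i\,h^7K_{\chi f}f\,dpdxdt\Big\}.
\end{equation}
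Take $R$ so large that $p_0\leq R$ on the support of $F_0$. By \eqref{2.2} and \eqref{4.7}, the initial terms sum to at most $C\sum_i2^{\alpha i}\v_{i0}\leq C$.

Write the other terms by means of \eqref{2.6}. We have $\Theta_i\leq C_*2^{-i}$ and $h\leq C_*$. Since $K_{\chi f}f\leq C_*w^{-1}$, the part with $p_0'>R$ contributes at most $C_*/R$. The part with $\iota(p,q)>R$ also contributes at most $C_*/R$, because $B_*\lesssim2^{-R}$ there. In the remaining part we use that, when $p_0'\leq4zp_0$,
\begin{equation}\label{4.11}
f(p)h(p')^7=\Big(\f{w(p')}{w(p)}\Big)^{\f78}\phi(p)^{\f18}\phi(p')^{\f78}\leq Cz^3\,\phi(p)^{\f18}\phi(p')^{\f78}.
\end{equation}
Apply Lemma \ref{lem2.3} to $\Theta_i1_{p_0\leq R}$, and integrate against $\chi f(q)dq$. At each $(t,x)$, the collisions with $\iota(p,q)=j\leq R$ contribute at most
$$C\v_{ij}^\alpha\sum_{l\geq j}\int\nu_l\phi\,dp\leq C\v_{ij}^\alpha\,2^{-\alpha j}\sum_{l\geq0}2^{\alpha l}\int\nu_l\phi\,dp.$$
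Therefore
$$Y\leq C+C\gamma(\lambda)Y+C_*/R.$$
By \eqref{4.8} we can fix $\lambda=\lambda(F_0,T,A)$ with $C\gamma(\lambda)\leq\f12$. Then we take $R\geq C_*$, and finally $m$ large. This gives $Y\leq C$.

Now integrate \eqref{4.9}, and use \eqref{4.11} and Lemma \ref{lem2.3} with $\Theta=1$. We obtain
\begin{equation}\label{4.12}
\sup_{0\leq t\leq T}\iint\phi\,dpdx\leq C+Ce^{\lambda T}\sum_{j\geq0}2^{-\alpha j}\,Y\leq C.
\end{equation}

\medskip

\noindent{\it Step 3. The $L^\infty$ estimate.} Let $Z=(\int\phi\,dp)^{1/4}$. By \eqref{4.12}, $\|Z(t)\|_{L^4_x}\leq C$. Use the Duhamel formula, Lemma \ref{lem2.2}, and the change of variables $v=\hat p$, for which $dp=p_0^5\,dv$. Then
$$n(t,x)\leq C+C\int_0^t\int_{|v|<1}Z(t-r,x-rv)\,dvdr\leq C+C\int_0^Tr^{-\f34}\,dr\leq C.$$
The lemma now follows from \eqref{3.2}. $\hfill\Box$

\subsection{Proof of Theorem \ref{thm1.3}}

By finite speed of propagation, the case $\Omega=\R^3$ reduces to that of a large torus. By \eqref{4.3}, the current of $F$ on $[0,T]$ is $A$-transparent with $A$ independent of $T<T_*$. Lemma \ref{lem4.2}, applied to a constant sequence, bounds $wF$ on $[0,T_*)$. Hence $\|F\|_\X$ is bounded, and Lemma \ref{lem3.1} continues the solution. $\hfill\Box$

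\section{Construction of the Beams}

Fix $F_0$, $T$ and $\v$ as in Theorem \ref{thm1.2}. We take $\Omega=\T^3$ until the last paragraph of this section. A direction $e\in\mathbb{S}^2$ is called rational if it is a multiple of an integer vector.

\subsection{Choice of the Densities}

\begin{lemma}\label{lem5.1}
There is a constant $H=H(F_0,T)$ such that every solution of \eqref{3.1} on $[0,T]$ with $f(0)=F_0$ satisfies \eqref{1.11}, whatever the beams and the truncation.
\end{lemma}
\noindent{\bf Proof.} Put $\ell=\ln(1+f/J)\geq0$ and $\mathcal{E}(t)=\iint\{(f+J)\ell-f\}\,dpdx\geq0$. By \eqref{3.2}, all the integrals below converge, and
$$\mathcal{E}'+\iint af\ell\,dpdx=\chi\iint Q(f,f)\,\ell\,dpdx.$$
We have $Q(f,f)=Q(f+J,f+J)-Q(f,J)-Q(J,f)$ and $\ell=\ln(f+J)+p_0$. By \eqref{1.5}, the first term gives a nonpositive contribution. In the other two we drop the gain terms. Thus
$$\int Q(f,f)\,\ell\,dp\lesssim\int f\ell\,dp+\int f\,dp\int J\ell\,dp\lesssim\int f\ell\,dp.$$
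The last step is the Chebyshev integral inequality for the measure $Jdp$, since $\ell$ is an increasing function of $f/J$.

The mass of $f$ does not increase, so $\iint f\ell\,dpdx\leq\mathcal{E}+\|F_0\|_{L^1}$. The Gronwall inequality gives
$$\int_0^T\iint af\ell\,dpdxdt\leq H(F_0,T).$$
Finally, $b_i(t,x+te_i)\geq b_i(0,x)$ by the second equation of \eqref{3.1}. This proves \eqref{1.11}. $\hfill\Box$

\begin{lemma}\label{lem5.2}
There are finitely many rational directions $e_i$ and smooth functions $b_i(0)\geq0$, with $\sum_i\|b_i(0)\|_{L^1}\leq\v/4$, such that \eqref{1.10} has a solution on $[0,T]$ with $f(0)=F_0$. The $b_i(0)$ are supported within distance $2T+1$ of the spatial support of $F_0$.
\end{lemma}
\noindent{\bf Proof.} Choose, in this order,
$$\Lambda>\f{4H}\v,\qquad A=C_T(\Lambda+2),\qquad M=\big(C_1(F_0,T,A)+1\big)\int w^{-1}dp.$$
Here $C_T$ is the constant in \eqref{4.3}, and $C_1$ is that of Lemma \ref{lem4.2}. Enumerate the rational directions as $e_1,e_2,\dots$.

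Fix $m\geq1$. Let $\{\zeta_l\}$ be a finite smooth partition of unity on $\T^3$ by nonzero functions whose supports have diameter at most $1/m$. Choose $\Gamma$ with $\Gamma\Lambda\min_l\int\zeta_l\,dx>H$. Given numbers $c_{il}\in[0,\Gamma]$, $1\leq i\leq m$, solve \eqref{3.1}, truncated at level $M$, with
$$f(0)=F_0,\qquad b_i(0)=\sum_lc_{il}\zeta_l.$$
Set
$$\mathcal{S}_{il}(c)=\int\zeta_l(x)\,\mathcal{S}_T[f](x,e_i)\,dx\Big/\int\zeta_l(x)\,dx.$$
By Lemma \ref{lem3.1} and dominated convergence, these are continuous functions of $c$. The Brouwer theorem provides $c$ such that
$$c_{il}=\Gamma\min\big\{1,(\mathcal{S}_{il}(c)-\Lambda)_+\big\}\qquad\mbox{for all }i,l.$$
Let $f^m$ be the corresponding solution. Since $c_{il}>0$ implies $\mathcal{S}_{il}>\Lambda$, Lemma \ref{lem5.1} gives
\begin{equation}\label{5.1}
\sum_i\|b_i(0)\|_{L^1}=\sum_{i,l}c_{il}\int\zeta_l\,dx\leq\f H\Lambda\leq\f\v4.
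\end{equation}
In particular $c_{il}<\Gamma$, and therefore $\mathcal{S}_{il}<\Lambda+1$ for all $i,l$. Moreover, $c_{il}>0$ requires that some light ray starting in the support of $\zeta_l$ meet the support of $f^m$. This gives the claim about supports.

Now let $m\to\infty$. By Lemma \ref{lem3.1}, the currents $(n^m,\mathbf{j}^m)$ are uniformly bounded. A subsequence converges weakly-$*$, and the limit satisfies \eqref{4.1}. By \eqref{4.3}, for $i\leq m$ and every bounded interval $I$,
$$\int\zeta(x)\int_I(n^m-e_i\cdot\mathbf{j}^m)(t,x+te_i)\,dtdx\leq A\,\varpi(|I|)\int\zeta\,dx$$
whenever $\zeta$ is a nonnegative combination of the $\zeta_l$. As $m\to\infty$, such combinations approximate any nonnegative continuous function uniformly. So the limit current is $A$-transparent.

By Lemma \ref{lem4.2}, for some large $m$ we have $wf^m\leq C_1+1$, and hence $\|f^m(t)\|_\X\leq M$, on $[0,T]$. For this $m$ we have $\chi\equiv1$. $\hfill\Box$

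\subsection{Separation of the Beams}

\begin{lemma}\label{lem5.3}
In Lemma \ref{lem5.2}, with $\v/4$ replaced by $\v/2$, we may require in addition that there be $\eta_i\in C^\infty(\T^3;[0,1])$ with pairwise disjoint supports such that
\begin{equation}\label{5.2}
e_i\cdot\nabla\eta_i=0,\qquad\eta_ib_i(0)=b_i(0).
\end{equation}
\end{lemma}
\noindent{\bf Proof.} Lines of rational direction are closed curves in $\T^3$. The translations which make one such curve meet another form a set of dimension at most two. So we can choose pairwise disjoint closed lines with directions $e_i$. In disjoint tubes around them take smooth functions $\theta_i\geq0$ and $0\leq\tilde\eta_i\leq1$, constant in the direction $e_i$, such that $\theta_i$ has mean one on $\T^3$ and $\tilde\eta_i\theta_i=\theta_i$.

Let $(f,b_i)$ be the solution from Lemma \ref{lem5.2}. For an integer $N$ consider the approximate solution $(f,\,b_i\,\theta_i(N\cdot))$. It is bounded uniformly in $N$, and it solves the second equation of \eqref{1.10} exactly. Its error in the mild form of the first equation is
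\begin{equation}\label{5.3}
\sum_iS(t)\int_0^tV_i(t',x,p)\,\big\{\theta_i(N(x+t'\hat p))-1\big\}\,dt',
\end{equation}
where $V_i=\{(1-e_i\cdot\hat p)b_if\}^\#\in C([0,T];\X)$.

For almost every $p$ we have $\mathbf{k}\cdot\hat p\neq0$ for all $\mathbf{k}\in\mathbb{Z}^3\setminus\{0\}$. For such $p$, the Fourier series of $\theta_i$ shows that
$$\sup_x\ \sup_{0\leq t_1<t_2\leq T}\Big|\int_{t_1}^{t_2}\big\{\theta_i(N(x+t'\hat p))-1\big\}\,dt'\Big|\longrightarrow0\qquad\mbox{as }N\to\infty.$$
Approximate $V_i$ by step functions of time, and use dominated convergence in $p$. It follows that \eqref{5.3} tends to zero in $\X$, uniformly in $t$.

By Lemma \ref{lem3.2}, for large $N$ system \eqref{1.10} has a solution on $[0,T]$ with data $F_0$ and $b_i(0)\theta_i(N\cdot)$. The masses of the new beams converge to those of the old ones. It remains to take $\eta_i=\tilde\eta_i(N\cdot)$. $\hfill\Box$

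\subsection{Proof of Theorem \ref{thm1.2}}

Fix the solution $(f,b_i)$ given by Lemma \ref{lem5.3}. By Lemma \ref{lem3.1} and the Duhamel formula,
$$\bar f(p):=\sup_{0\leq t\leq T}\|f(t,\cdot,p)\|_{C^1_x}\in L^1(\R^3).$$
Take a probability density $\varphi\in C_c^\infty(\R^3)$ and a large number $P$. Let $G_i$ solve the linear problem
\begin{equation}\label{5.4}
\begin{cases}
\partial_tG_i+\hat p\cdot\nabla_xG_i=2Q_+(G_i,f)-\nu[f]\,G_i,\\[1mm]
G_i(0,x,p)=b_i(0,x)\,P^{-\f32}\varphi\big(P^{-\f12}(p-Pe_i)\big).
\end{cases}
\end{equation}
Put $G=\sum_iG_i$ and $U=f+G$. Then
\begin{equation}\label{5.5}
\partial_tU+\hat p\cdot\nabla_xU-Q(U,U)=f\,(\nu[G]-a)-Q(G,G).
\end{equation}
We show that the right side tends to zero in $\X$ as $P\to\infty$. All the limits below are uniform in $t\in[0,T]$.

\medskip

\noindent{\it Step 1. The beams stay collimated.} Fix $i$ and write $e=e_i$. Call a family of functions $\bar G(p)\geq0$, indexed by $P$, \emph{collimated} if it is bounded in $L^1$ and $\int|\hat p-e|\bar G\,dp\to0$. In that case $\int\psi\bar G\,dp\to0$ for every bounded $\psi$ which tends to zero as $\hat p\to e$. Note that $\hat p\to e$ forces $p_0\to\infty$.

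We claim that $Q_+(\cdot,\bar f)$ preserves collimated families. In a collision $\langle p',q\rangle\geq z\langle p,q\rangle$. Since $\langle p,q\rangle\geq p_0/(2q_0)$ and $\langle p',q\rangle\leq2p_0'q_0$, we get $p_0'\geq zp_0/(4q_0^2)$. Also, $p_0-e\cdot p$ is a positive collision invariant. Hence
$$\f12|\hat p'-e|^2\leq1-e\cdot\hat p'\leq\f{4q_0^2}z\Big(1-e\cdot\hat p+\f{2q_0}{p_0}\Big).$$
For fixed $q$ and $z>0$ the right side tends to zero as $\hat p\to e$. By dominated convergence, so does the bounded function $\iint v_\phi\sigma\,\bar f(q)\,|\hat p'-e|\,d\omega dq$. The claim follows from \eqref{1.4}.

Let $\mathcal{K}=2Q_+(\cdot,\bar f)+C\|\bar f\|_{L^1}$, a bounded positive operator on $L^1(\R^3)$. Iterating the Duhamel formula for \eqref{5.4}, we obtain
$$\|G_i(t,\cdot,p)\|_{C^1_x}\leq\bar G_i(p):=\big(e^{T\mathcal{K}}\|G_i(0)\|_{C^1_x}\big)(p).$$
The initial family is collimated, and the exponential series converges in $L^1$ uniformly in $P$. Thus $\bar G_i$ is collimated. In particular $U$ is bounded in $C([0,T];\X)$.

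\medskip

\noindent{\it Step 2. The beams act as absorbers.} We have $\f12g\sqrt s=(\langle p,q\rangle^2-1)^{1/2}$ and $\bar\sigma(g)\to1$. So $B(p,q)\to1-e\cdot\hat q$ as $\hat p\to e$, for each $q$. Consequently
\begin{equation}\label{5.6}
\iint\big|B(p,q)-(1-e\cdot\hat q)\big|\,\bar G_i(p)\bar f(q)\,dpdq\longrightarrow0.
\end{equation}
Let $\tilde b_i=\int G_i\,dp$. Integrating \eqref{5.4} in $p$, and using Step 1 and \eqref{5.6}, we get
$$\partial_t\tilde b_i+e\cdot\nabla_x\tilde b_i=\int(e-\hat p)\cdot\nabla_xG_i\,dp+\int\nu[f]\,G_i\,dp=\tilde b_i\,(n-e\cdot\mathbf{j})+o(1)$$
uniformly in $x$. Since $\tilde b_i(0)=b_i(0)$, it follows that $\tilde b_i\to b_i$ uniformly. Using \eqref{5.6} again, we conclude that $f(\nu[G]-a)\to0$ in $\X$.

\medskip

\noindent{\it Step 3. The beams do not interact.} By \eqref{2.1} and Step 1,
$$\|Q(G_i,G_i)\|_\X\lesssim\iint|\hat p-\hat q|\,\bar G_i(p)\bar G_i(q)\,dpdq\longrightarrow0.$$
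By \eqref{5.2}, the function $(1-\eta_i)G_i$ solves the equation in \eqref{5.4} with zero datum and the additional source $G_i\,(e_i-\hat p)\cdot\nabla\eta_i$. This source tends to zero in $\X$, and therefore so does $(1-\eta_i)G_i$. For $i\neq l$ we have $Q(\eta_iG_i,\eta_lG_l)=0$, because the supports in $x$ are disjoint. Thus $Q(G,G)\to0$ in $\X$.

\medskip

By \eqref{5.5} and Lemma \ref{lem3.2}, for large $P$ the solution of the Boltzmann equation with datum $F_0+G(0)$ exists in $\X$ on $[0,T]$. It is regular by Lemma \ref{lem3.1}. The function $G_0=G(0)$ is nonnegative, smooth and compactly supported. It satisfies $\|G_0\|_{L^1}\leq\v/2$ and $\|G_0\|_{C^k}=O(P^{-3/2})$, which gives \eqref{1.8}.

If $\Omega=\R^3$, let $F_0$ be supported in $\{|x|\leq R_0\}$. Carry out the construction on a torus of side $L>2(R_0+3T+1)$. By Lemma \ref{lem5.2}, $G_0$ is supported in $\{|x|\leq R_0+2T+1\}$. The solution then stays inside one period cell up to time $T$, so it defines a regular solution on $\R^3$. $\hfill\Box$

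\section{Generic Well-posedness}

We first record a semicontinuity property of the map $\Phi$ in \eqref{1.7}.

\begin{lemma}\label{lem6.1}
If $F^m\to F$ in $C([0,T];L^1_+)$, then along a subsequence $\Phi[F]\leq\liminf\Phi[F^m]$ almost everywhere. In particular,
$$\mathcal{I}_T(F)=\int_0^T\big(\|\Phi[F](t)\|_{L^1}-\|F(0)\|_{L^1}\big)\,dt$$
is lower semicontinuous on $C([0,T];L^1_+)$.
\end{lemma}
\noindent{\bf Proof.} By \eqref{2.1}, for every $p$,
$$\int_0^T\int_\Omega\big|\nu[F^m]-\nu[F]\big|^\#\,dxdt\lesssim T\sup_t\|F^m(t)-F(t)\|_{L^1}.$$
So, along a subsequence, the exponential factors in \eqref{1.7} converge for almost every $(x,p)$. We may also assume that $F^m\to F$ and $F^m(0)\to F(0)$ almost everywhere. By the invariance of the collision measure, $F^m(p')F^m(q')$ then converges almost everywhere for that measure. Both claims follow from the Fatou lemma. $\hfill\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm1.1}:} For an integer $k\geq1$, let $\mathcal{R}_k$ be the set of nonnegative $C^\infty_c$ data which have a regular solution on $[0,k]$. By Theorem \ref{thm1.2}, it is dense in $L^1_+$ and in $\mathcal{Z}$.

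Let $\bar F_0\in\mathcal{R}_k$ and let $\bar F$ be its solution. Then $\mathcal{I}_k(\bar F)=0$. By Lemma \ref{lem6.1} there is $\eta\in(0,1/k)$ such that $\mathcal{I}_k\geq-1/k$ on the closed ball of radius $\eta$ around $\bar F$ in $C([0,k];L^1_+)$. By Lemma \ref{lem3.3} there is $r=r(\bar F_0,k)\in(0,\eta)$ such that every weak solution starting within distance $r$ of $\bar F_0$ stays within distance $\eta$ of $\bar F$ on $[0,k]$. Define
$$\mathcal{G}=\bigcap_{k\geq1}\ \bigcup_{\bar F_0\in\mathcal{R}_k}\big\{F_0\in L^1_+:\ \|F_0-\bar F_0\|_{L^1}<r(\bar F_0,k)\big\}.$$
By the Baire theorem, $\mathcal{G}$ is a dense $G_\delta$ set in $L^1_+$, and $\mathcal{G}\cap\mathcal{Z}$ is one in $\mathcal{Z}$.

Let $F_0\in\mathcal{G}$. For each $k$ choose a ball of the $k$-th union which contains $F_0$, and let $\bar F^k$ and $\eta_k$ be the corresponding solution and radius. Then $\bar F^m(0)\to F_0$. For fixed $k$ and large $m$, the datum $\bar F^m(0)$ therefore lies in the $k$-th ball, and
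$$\sup_{0\leq t\leq k}\|\bar F^m(t)-\bar F^k(t)\|_{L^1}\leq\eta_k<\f1k.$$
So $\bar F^m$ converges in $C([0,T];L^1)$ for every $T$. The limit $F$ has datum $F_0$, conserves mass, and lies within distance $\eta_k$ of $\bar F^k$ on $[0,k]$.

Lemma \ref{lem6.1} gives $\Phi[F]\leq F^\#$ almost everywhere. Hence, for every $k$,
$$\int_0^k\|F^\#(t)-\Phi[F](t)\|_{L^1}\,dt=-\mathcal{I}_k(F)\leq\f1k.$$
Thus \eqref{1.7} holds for almost every $t$. In particular, for almost every $(x,p)$, the function $Q_+(F,F)^\#$ is locally integrable in time, and $\Phi[F]$ is continuous in time. Since $F^\#$ is continuous in $L^1$, \eqref{1.7} holds for every $t$. So $F$ is a weak solution, and (3) is proved.

Finally, let $F^m$ be weak solutions with $F^m(0)\to F_0$. For fixed $k$ and large $m$, the datum $F^m(0)$ lies in the $k$-th ball. Then
$$\sup_{0\leq t\leq k}\|F^m(t)-F(t)\|_{L^1}\leq\f2k.$$
This proves (2). Applied to a constant sequence, it proves uniqueness. $\hfill\Box$

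\section{Appendix}

\noindent{\bf Proof of Lemma \ref{lem2.3}:} Let $d\mu=z^31_{\{\iota(p,q)=j\}}d\pi_q$ and $W=\int_{\{\iota(p,q)\geq j\}}B_*\phi\,dp$. Since $E'\leq E$, we have $\iota(p',q)\geq j$ for $\mu$-almost every pair. By \eqref{2.4} and \eqref{2.5},
\begin{equation}\label{7.1}
\int\phi(p)\,d\mu\leq W,\qquad\int\phi(p')\,d\mu\leq W.
\end{equation}
By the H\"older inequality, the integral to be estimated is at most $W$. Writing $[\Theta]_{\rho_j}=\eta^7$, we may therefore assume $0<\eta<\f12$. Define
$$\bar\Theta(p)=\int_\eta^{1-\eta}\int\Theta(zE,\xi')\,c(\xi,d\xi')\,dz.$$
We claim that
\begin{equation}\label{7.2}
\int\bar\Theta(E,\xi)\,c(\xi',d\xi)\lesssim\eta^2
\end{equation}
for every $p'=(E',\xi')$ and every $z\in(\eta,1-\eta)$ such that $E=E'/z$ belongs to the class $j$.

Assume \eqref{7.2} for the moment. Split the integral into three parts, and apply the H\"older inequality and \eqref{7.1} to each.

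\smallskip

\noindent{\it Case 1: $z\notin(\eta,1-\eta)$.} On this set $\int\phi(p)d\mu\leq2\eta W$. The contribution is at most $(2\eta)^{1/8}W$.

\noindent{\it Case 2: $z\in(\eta,1-\eta)$ and $\bar\Theta(p)\leq\eta$.} On this set $\int\Theta(p')^8\phi(p)d\mu\leq\eta W$. The contribution is at most $\eta^{1/8}W$.

\noindent{\it Case 3: $z\in(\eta,1-\eta)$ and $\bar\Theta(p)>\eta$.} On this set $1\leq\bar\Theta(p)/\eta$, so \eqref{2.5} and \eqref{7.2} give $\int\phi(p')d\mu\lesssim\eta W$. The contribution is at most $C\eta^{7/8}W$.

\smallskip

\noindent Since $\eta^{1/8}=[\Theta]_{\rho_j}^\alpha$, the lemma follows.

It remains to prove \eqref{7.2}. Its left side is the integral over $z''\in(\eta,1-\eta)$ of the expectation of $\Theta(z''E,\xi'')$. Here $\xi''$ is obtained from $\xi'$ by two steps on $\mathbb{S}^2$ in independent uniform directions. By \eqref{2.3}, the lengths $\vartheta_1,\vartheta_2\leq\f\pi2$ of these steps satisfy
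$$\f{2\eta}{E+2}\leq\sin^2\vartheta_l\leq\f2{\eta(E+2)},\qquad l=1,2.$$
The law of $\xi''$ is invariant under rotations about $\xi'$, and
$$\xi'\cdot\xi''=\cos\vartheta_1\cos\vartheta_2+\sin\vartheta_1\sin\vartheta_2\cos\psi$$
with $\psi$ uniformly distributed. So this law is carried by an annulus of area
$$4\pi\sin\vartheta_1\sin\vartheta_2\geq\f{8\pi\eta}{E+2}.$$
The annulus lies in a cap $\mathcal{C}$ around $\xi'$ of radius $C(\eta(E+2))^{-1/2}$, independent of $z''$. The density of the law with respect to the normalized area of the annulus is $\f2\pi(1-\cos^2\psi)^{-1/2}$. It is bounded in weak $L^2$, because $\cos\psi$ is uniformly distributed on $[-1,1]$ under the normalized area. Since $0\leq\Theta\leq1$, the expectation is at most
$$C\Big(\f{E+2}\eta\int_{\mathcal{C}}\Theta(z''E,\xi'')\,d\xi''\Big)^{\f12}.$$
Let $U=\{\eta E<E''<E,\ \xi''\in\mathcal{C}\}$. On $U$ we have $\sqrt{E''(E''+2)}\geq\eta\sqrt{E(E+2)}$. By the Cauchy--Schwarz inequality in $z''$, the left side of \eqref{7.2} is at most
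\begin{equation}\label{7.3}
C\Big(\f{E+2}{\eta^2E\sqrt{E(E+2)}}\int_U\Theta\,\f{dp}{p_0}\Big)^{\f12}.
\end{equation}

Since $\rho_j\lesssim\min\{1,\sqrt E\}$, the kinetic energy is at most $CE$ on $U^{\rho_j}$. The directions in $U^{\rho_j}$ lie in a set of area at most $C/(\eta(E+2))$. This is trivial if $\eta E$ is bounded. If $\eta E$ is large, it holds because a ball $\mathbb{B}(u,\f12)$ with $u\in U$ subtends an angle at most $C/(\eta E)$ in the rest frame of $q$. By \eqref{2.2},
$$\int_U\Theta\,\f{dp}{p_0}\lesssim\eta^7\,\f{E\sqrt{E(E+2)}}{\eta(E+2)}.$$
Thus \eqref{7.3} is at most $C\eta^2$, which proves \eqref{7.2}. $\hfill\Box$

\end{document}
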